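\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rmk}{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\tv}[1]{\bigl\lVert #1\bigr\rVert_{\mathsf{TV}}}
\newcommand{\pmin}{p_{\min}}
\DeclareMathOperator{\Pois}{Pois}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}

\title{Universality of the Bernoulli--Laplace Limit Profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the \emph{bases-exchange walk} of a matroid of rank $k$ on $n$ elements and, more generally, of a measure on $k$-sets with log-concave generating polynomial. The uniform matroid gives the Bernoulli--Laplace urn, whose limit profile is known to be Gaussian, Poisson or Gumbel according to the size of $k^2/n$. We show that these profiles are universal. Suppose that $n\gg k\log n$ and that the marginals $p_e$ satisfy $\min_e p_e\gg1/n$. Then, from a typical initial state, at time $t=\frac12\log n+\theta$,
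\[
d_{\mathsf{TV}}(t)=\tv{\textstyle\bigotimes_e\Pois(p_e^2+p_ee^{-t})-\bigotimes_e\Pois(p_e^2)}+o(1).
\]
No symmetry is assumed. In particular, this determines the profile of the edge-swap walk on the spanning trees of every simple graph with $N$ vertices and $\gg N\log N$ edges. The main step approximates the heat kernel in $L^2$ by an explicit Poisson kernel, without identifying any eigenfunction.
\end{abstract}

{\small
\noindent\emph{Keywords:} cutoff, limit profile, universality, matroid, log-concave polynomial, spanning tree

\noindent\emph{MSC 2020 subject classifications:} 60J27, 60J10, 05B35, 60C05}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{Bernoulli--Laplace urn} moves a $k$-subset of an $n$-set by exchanging one element at a time. Diaconis and Shahshahani \cite{DS87} proved that it has \emph{cutoff}: its distance to equilibrium falls from near $1$ to near $0$ over a comparatively short window. Olesker-Taylor and Schmid \cite{OS24} found the curve traced inside this window, the \emph{limit profile}. It is Gaussian if $k\gg\sqrt n$, Poisson if $k\asymp\sqrt n$ and Gumbel if $1\ll k\ll\sqrt n$.

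The urn is the most symmetric member of a large family. Allow only those $k$-sets which are spanning trees of a graph, or bases of a vector space, or bases of any matroid. Exchanging one element at a time then gives the \emph{bases-exchange walk}, a standard algorithm for sampling such objects. In general it has no symmetry, no one-dimensional projection and no explicit spectrum.

We prove that the curves found for the urn describe this family too. Under two conditions on $k$, $n$ and the one-element marginals, the limit profile is an explicit function of those marginals. The rest of the structure of the matroid has no effect on it.

\subsection{Model and Main Results}

\begin{defn}[Log-Concave Measure]
Let $E$ be a set of size $n$, and let $\pi$ be a probability measure on the $k$-subsets of $E$. Call $\pi$ \emph{log-concave} if $\log g_\pi$ is concave on $(0,\infty)^E$, where
\[
g_\pi(z):=\sum_S\pi(S)\prod_{e\in S}z_e.
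\]
The sets in the support of $\pi$ are its \emph{bases}. Its \emph{marginals} are $p_e:=\pi\{S:e\in S\}$, so that $\sum_ep_e=k$. We discard elements which lie in no basis; thus $\pmin:=\min_ep_e>0$.
\end{defn}

A \emph{weighted matroid} is a measure $\pi(S)\propto\prod_{e\in S}w_e$ on the bases of a matroid, with all $w_e>0$. Every weighted matroid is log-concave \cite{AOV21,BH20}. So is every strongly Rayleigh measure on $k$-sets, and in particular every determinantal one; see \cite{ALOVV21}.

\begin{defn}[Bases-Exchange Walk]
Each element of the current basis $S$ carries a rate-$1$ clock. When the clock of $a$ rings, remove $a$ and insert an element $v$, possibly $a$ itself, with probability $q(v\mid S-a)$ proportional to $\pi(S-a+v)$. The resulting chain $(X_t)_{t\ge0}$ is reversible with respect to $\pi$. Write
\[
d_x(t):=\tv{\P_x(X_t\in\cdot)-\pi}.
\]
\end{defn}

There are $k$ exchanges per unit time on average. We consider sequences of measures with $n\to\infty$, and a \emph{typical} initial state $X\sim\pi$. Convergence of $d_X(t)$ in probability thus describes $d_x(t)$ for all $x$ outside a set of $\pi$-measure $o(1)$. Our standing conditions are
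\begin{equation}\label{eq:hyp}
\frac{k\log n}{n}\to0\qquad\text{and}\qquad n\pmin\to\infty.
\end{equation}

\begin{introthm}[Universal Limit Profile]\label{thm:A}
Consider any sequence of log-concave measures satisfying \eqref{eq:hyp}. Fix $\theta\in\R$ and let $t:=\frac12\log n+\theta$. Then,
\[
d_X(t)-\tv{\textstyle\bigotimes_{e\in E}\Pois(p_e^2+p_ee^{-t})-\bigotimes_{e\in E}\Pois(p_e^2)}\to0\quad\text{in probability}.
\]
\end{introthm}

Here $p_e^2$ is the probability that $e$ lies in two independent bases, and $p_ee^{-t}$ is the probability that $e$ lies in the initial basis and is not removed by time $t$.

Say that the marginals are \emph{flat} if $\sum_e|p_e-k/n|=o(k)$. In this case we recover exactly the three curves of the urn.

\begin{introthm}[The Three Profiles]\label{thm:B}
Consider any sequence of log-concave measures with flat marginals satisfying \eqref{eq:hyp}. For every $\theta\in\R$, the following limits hold in probability.
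\begin{enumerate}[label=(\alph*)]
\item If $k^2/n\to\infty$, then
\[
d_X(\tfrac12\log n+\theta)\to\tv{\mathcal N(e^{-\theta},1)-\mathcal N(0,1)}.
\]
\item If $k^2/n\to\alpha\in(0,\infty)$, then
\[
d_X(\tfrac12\log n+\theta)\to\tv{\Pois(\alpha+\sqrt\alpha\,e^{-\theta})-\Pois(\alpha)}.
\]
\item If $k^2\ll n\ll k^2\log k$, and $p_e\asymp k/n$ uniformly in $e$, then
\[
d_X(\log k+\theta)\to1-\exp(-e^{-\theta}).
\]
\end{enumerate}
\end{introthm}

For spanning trees, the conditions reduce to a count of edges.

\begin{introcor}[Spanning Trees]\label{cor:C}
Let $\pi$ be uniform on the spanning trees of a connected simple graph with $N\to\infty$ vertices and $n\gg N\log N$ edges. Then Theorem~\ref{thm:A} applies, with $p_e$ the effective resistance across $e$. If the graph is $d$-regular, then the profile is that of Theorem~\ref{thm:B}(a) when $d/N\to0$, and that of Theorem~\ref{thm:B}(b) with $\alpha=2/\gamma$ when $d/N\to\gamma>0$.
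\end{introcor}

Thus spanning trees of the complete graph have the Poisson profile with $\alpha=2$. Likewise, the minimally rigid (Laman) graphs on $N$ labelled vertices are the bases of a matroid with $k=2N-3$, $n=\binom N2$ and equal marginals. They have the Poisson profile with $\alpha=8$.

For sparser matroids we locate the cutoff, now from the worst initial state and with no restriction on the size of the ground set.

\begin{introthm}[Worst-Case Cutoff]\label{thm:D}
For every weighted matroid of rank $k$, every basis $x$ and every $t\ge0$,
\[
d_x(t)\le ke^{-t}+\bigl(\tfrac12kte^{-t}\log k\bigr)^{1/2}.
\]
Hence, as $k\to\infty$, the $\varepsilon$-mixing time is at most $\log k+2\log\log k+O_\varepsilon(1)$. If $\sum_{e\in x}p_e\le k^{o(1)}$, then $d_x((1-\varepsilon)\log k)\to1$ for all $\varepsilon\in(0,1)$. In particular, there is worst-case cutoff at time $\log k$ whenever $\sum_ep_e^2\le k^{o(1)}$.
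\end{introthm}

\begin{rmk}
We record how far the hypotheses are needed, and what remains open.

The condition $k\log n\ll n$ is sharp. Time $T$ in the urn of \cite{OS24} is time $2(n-k+1)T/n^2$ for our walk on the uniform matroid. If $k\log n/n\to\gamma>0$, their theorem therefore gives the shift $e^{-\theta-\gamma/2}$ in place of $e^{-\theta}$ in Theorem~\ref{thm:B}(a).

The initial state in Theorems~\ref{thm:A} and~\ref{thm:B} cannot be arbitrary. Choose one element independently from each of $k$ blocks of size $\lceil\sqrt k\rceil+1$. In each block give one special element probability $1/k$, and let the others be equally likely. Theorem~\ref{thm:B}(a) applies, so a typical start mixes at time $\frac34\log k+O(1)$. By Theorem~\ref{thm:D}, the basis of special elements needs time $(1+o(1))\log k$.

We do not prove cutoff in general when $n=O(k\log n)$, nor the Gumbel profile when $n\gtrsim k^2\log k$. For the urn itself, both cases are covered by \cite{OS24}. We do not know whether the condition on $\pmin$ can be removed.
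\end{rmk}

\subsection{Related Work on the Bases-Exchange Walk}

Feder and Mihail \cite{FM92} proved rapid mixing for balanced matroids. Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV24}, building on Kaufman and Oppenheim \cite{KO20}, showed that the spectral gap is at least $1$ for every log-concave measure. They also bounded the number of small eigenvalues, which is one of our inputs. Cryan, Guo and Mousa \cite{CGM21} proved that relative entropy decays at rate at least $1$. Anari, Liu, Oveis Gharan, Vinzant and Vuong \cite{ALOVV21} then obtained mixing time $O(\log k)$ from every basis. Ercan \cite{E26} recently classified the matroids with gap exactly $1$.

For unweighted matroids, \cite{CGM21} gives mixing time at most $\log k+\log\log n+O(1)$. This already has the leading term of Theorem~\ref{thm:D} when $\log n\le k^{o(1)}$. The new point in that theorem is that the sharp leading term holds for all $n$ and all weights. For the bases of $\mathbb F_2^k$, for example, it replaces the bound $2\log k+O(1)$ by cutoff at $\log k$.

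General cutoff criteria, such as that of Pedrotti and Salez \cite{PS26}, need control of the law of the chain at intermediate times. This usually comes from non-negative curvature, but bases-exchange walks can be negatively curved \cite{D25}.

\subsection{Previous Work on Limit Profiles}

Teyssier \cite{T20} obtained the profile of random transpositions from representation theory. Nestoridi and Olesker-Taylor \cite{NO22} extended his method to reversible chains and Gelfand pairs. Within the Bernoulli--Laplace family, profiles have since been found for many-urn models by Shen \cite{S26} and by Goenka and Prodromidis \cite{GP26}. The applications in these works have a large symmetry group or explicit eigenfunctions. We know of no published total-variation profile for a bases-exchange walk beyond uniform matroids and product chains.

\subsection{Methods for Establishing the Limit Profile}

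The proof in \cite{OS24} uses that the overlap $|X_0\cap X_t|$ is a birth--death chain, and takes its scaling limit. For a general matroid the overlap is not Markovian. We must prove that the set $X_0\cap X_t$ nevertheless carries all the remaining information.

We compare the heat kernel $f_t$ with an explicit function $R$ of $X_0\cap X_t$, by estimating the three terms in
\[
\|f_t-R\|^2=\|f_t\|^2-2\langle f_t,R\rangle+\|R\|^2.
\]
Log-concavity bounds the first and last terms from above. The main new step is a lower bound on the middle term. We take $R$ to be the heat kernel of independent $M/M/\infty$ queues, restricted to bases. Its expansion in Charlier polynomials has non-negative coefficients. These polynomials need not be eigenfunctions of our walk, nor orthogonal under $\pi$. Nevertheless, Jensen's inequality applied jointly to the degree and the eigenvalue reduces the middle term to a computation about a single exchange. The three bounds agree to first order.

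Comparison in $L^2$ with a tractable law has been used to find profiles by Nestoridi \cite{N24} and by Jain and Sawhney \cite{JS24}, in both cases with explicit spectral information. A single $M/M/\infty$ queue appears in \cite{OS24} as the limit of the urn when $k\asymp\sqrt n$.

\subsection{Outline of Proof}

\begin{itemize}
\item[\S\ref{sec:red}] We prove a non-asymptotic $L^2$ approximation of the heat kernel.
\item[\S\ref{sec:gen}] We match moments with a Poisson likelihood ratio and deduce Theorem~\ref{thm:A}.
\item[\S\ref{sec:large}] We derive the Gaussian and Poisson profiles, and treat spanning trees.
\item[\S\ref{sec:small}] We derive the Gumbel profile.
\item[\S\ref{sec:worst}] We prove Theorem~\ref{thm:D}, by an independent entropy argument.
\end{itemize}

\subsection{Notation}

Throughout, $X$ and $Y$ are independent samples from $\pi$. Norms and inner products are those of $L^2(\pi)$ or $L^2(\pi\otimes\pi)$. For $A\subseteq E$, write $\pi[A]:=\P(A\subseteq X)$ and $u^A:=\prod_{e\in A}u_e$. The semigroup of the walk is $e^{-tL}$, where
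\[
L\varphi(x):=\sum_{a\in x}\sum_vq(v\mid x-a)\bigl(\varphi(x)-\varphi(x-a+v)\bigr),\qquad q(v\mid T)=\frac{\pi(T+v)}{\pi[T]}.
\]
The \emph{heat kernel} is $f_t(x,y):=\P_x(X_t=y)/\pi(y)$, so that $d_x(t)=\E(1-f_t(x,Y))_+$. We write $a\ll b$ if $a/b\to0$, $a\gtrsim b$ if $b=O(a)$, and $a\asymp b$ if $a\gtrsim b\gtrsim a$. In \S\ref{sec:red}, all implied constants are absolute.

\section{Reduction to a Poisson Kernel}\label{sec:red}

Fix a log-concave measure $\pi$ and a time $t>0$. Set
\[
\rho:=e^{-t},\qquad\Lambda:=n\rho^2,\qquad\delta:=\rho^2/\pmin,\qquad\eta:=(1+t)k\rho^2+(1+\Lambda)\delta.
\]
All errors will be controlled by $\eta$. We have
\begin{equation}\label{eq:small}
\rho^2\le k\rho^2\le\eta,\qquad\delta\le\eta,\qquad\rho^4\sum_ep_e^{-1}\le\Lambda\delta\le\eta,\qquad\Lambda\rho\le\eta.
\end{equation}
For the last bound, $\pmin\le k/n$ gives $\Lambda\le k\delta$, so $(\Lambda\rho)^2\le\Lambda\delta\cdot k\rho^2\le\eta^2$.

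For $z\in(0,1)$ and bases $x$ and $y$, define
\begin{equation}\label{eq:R}
R_z(x,y):=c(z)\prod_{e\in x\cap y}\Bigl(1+\frac{\hat z}{p_e}\Bigr),\qquad\text{where}\quad c(z):=e^{kz}(1-z)^{2k},\quad\hat z:=\frac z{(1-z)^2}.
\end{equation}

\begin{prop}\label{prop:main}
There is an absolute constant $\eta_0>0$ such that, if $\eta\le\eta_0$, then
\[
\|f_t-R_\rho\|^2=O(\eta e^\Lambda).
\]
\end{prop}

We need one lemma for each term in the expansion of the square.

\begin{lem}\label{lem:trace}
For all $t>0$, we have $\|f_t\|^2\le e^\Lambda$.
\end{lem}

\begin{lem}\label{lem:cross}
If $\rho^2\le\frac12$, then $\langle f_t,R_\rho\rangle\ge e^{\Lambda-3\eta}$.
\end{lem}

The third lemma covers other moments too, for later use. For $s\in[0,2]$ and $r\ge0$, let
\[
M_s(x):=\E\bigl[R_\rho(x,Y)^s\bigr],\qquad F_s(r):=\sum_ep_e^2\Bigl(\bigl(1+\tfrac r{p_e}\bigr)^s-1-\tfrac{sr}{p_e}\Bigr).
\]
Since $|(1+w)^{s-1}-1|\le w$ for $w\ge0$,
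\begin{equation}\label{eq:F}
|F_s'(r)|\le2nr,\qquad|F_s(\rho)|\le\Lambda,\qquad F_2(\rho)=\Lambda.
\end{equation}

\begin{lem}\label{lem:mom}
If $\eta$ is at most a small absolute constant, then, for all $s\in[0,2]$,
\[
\E[M_s(X)]=e^{F_s(\rho)+O(\eta)}\qquad\text{and}\qquad\E[M_s(X)^2]\le e^{2F_s(\rho)+O(\eta)}.
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We have $\|R_\rho\|^2=\E[M_2(X)]$. The three lemmas thus give
\[
\|f_t-R_\rho\|^2\le e^\Lambda\bigl(1-2e^{-3\eta}+e^{O(\eta)}\bigr)=O(\eta e^\Lambda).\qedhere
\]
\end{proof}

We now prove the lemmas. Log-concavity enters only through the following two standard facts. The first is a form of the \emph{entropic independence} of \cite{AJKPV22}; the second is the local expansion of \cite{ALOV24}. Let $(e_1,\dots,e_k)$ be a uniformly random ordering of $X$, and let $S_j:=\{e_1,\dots,e_j\}$.

\begin{lem}\label{lem:lc}
\begin{enumerate}[label=(\roman*)]
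\item For all $z\in(0,\infty)^E$, we have $\E[z^X]\le\exp\bigl(\sum_ep_e(z_e-1)\bigr)$.
\item For all $1\le j<k$, all possible values $T$ of $S_{j-1}$ and all $\psi:E\to\R$,
\[
\E[\psi(e_j)\psi(e_{j+1})\mid S_{j-1}=T]\le\E[\psi(e_j)\mid S_{j-1}=T]^2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) says that $\log g_\pi$ lies below its tangent plane at $\mathbf1$.

For (ii), let $h:=(\prod_{e\in T}\partial_e)g_\pi$. As $g_\pi$ is multi-affine, $h$ is the limit of $g_\pi/z^T$ as the variables in $T$ tend to infinity. So $h$ is log-concave. Given $S_{j-1}=T$, the law of $e_j$ is proportional to $\nabla h(\mathbf1)$, and that of $(e_j,e_{j+1})$ to $\nabla^2h(\mathbf1)$. The claim is unchanged on adding a constant to $\psi$, so assume that $\psi\cdot\nabla h(\mathbf1)=0$. Concavity of $\log h$ then gives $\psi^\top\nabla^2h(\mathbf1)\psi\le0$, as required.
\end{proof}

Lemma~\ref{lem:trace} follows from the eigenvalue count of \cite{ALOV24}. We include the argument.

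\begin{proof}[Proof of Lemma~\ref{lem:trace}]
Let $H_j$ be $L^2$ of the law of $S_j$; its dimension is at most $\binom nj$. Define $U_j:H_{j-1}\to H_j$ by $U_j\varphi(S):=\frac1j\sum_{a\in S}\varphi(S-a)$. Its adjoint is $U_j^*\varphi(T)=\E[\varphi(S_j)\mid S_{j-1}=T]$. Put $Q_j:=jU_jU_j^*$. Then $L=k-Q_k$, so the spectrum of $L$ lies in $[0,k]$.

Let $1\le j<k$ and $\varphi\in H_j$. By exchangeability and Lemma~\ref{lem:lc}(ii),
\begin{align*}
(j+1)\|U_{j+1}\varphi\|_{H_{j+1}}^2&=\|\varphi\|_{H_j}^2+j\,\E\bigl[\varphi(S_{j-1}+e_j)\varphi(S_{j-1}+e_{j+1})\bigr]\\
&\le\|\varphi\|_{H_j}^2+j\|U_j^*\varphi\|_{H_{j-1}}^2.
\end{align*}
That is, $(j+1)U_{j+1}^*U_{j+1}\preceq1+Q_j$. The left side has the same non-zero eigenvalues as $Q_{j+1}$. Let $n_j(u)$ be the number of eigenvalues of $Q_j$ exceeding $u$, with multiplicity. The min--max principle gives $n_{j+1}(u)\le n_j(u-1)$ for $u\ge1$. Hence, for $0\le i<k$,
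\[
n_k(k-i-1)\le n_{i+1}(0)\le\dim H_i\le\tbinom ni.
\]
So $L$ has at most $\binom ni$ eigenvalues in $[i,i+1)$. This also holds, trivially, for $i=k$. Therefore,
\[
\|f_t\|^2=\tr e^{-2tL}\le\sum_{i=0}^k\tbinom ni\rho^{2i}\le e^\Lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cross}]
\emph{Step 1: a positive expansion.} For $\beta\in\{0,1,2,\dots\}^E$, let $|\beta|:=\sum_e\beta_e$ and
\[
C_\beta(x):=\prod_{e\in E}\Bigl(\frac{p_e^{\beta_e}}{\beta_e!}\Bigr)^{1/2}\prod_{e\in x}\Bigl(1-\frac{\beta_e}{p_e}\Bigr).
\]
This is a product of normalised Charlier polynomials evaluated at $0$ and $1$. From the mean and variance of $\Pois(pz)$,
\[
\sum_{j\ge0}\frac{(pz)^j}{j!}\Bigl(1-\frac jp\Bigr)^i=e^{pz}\times\begin{cases}1&\text{if }i=0,\\1-z&\text{if }i=1,\\(1-z)^2+z/p&\text{if }i=2.\end{cases}
\]
Multiply over $e\in E$, taking $p=p_e$ and $i=\mathbf1\{e\in x\}+\mathbf1\{e\in y\}$. Since $\sum_ep_e=k$ and $|x|=|y|=k$, we obtain
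\begin{equation}\label{eq:mehler}
R_z(x,y)=\sum_\beta z^{|\beta|}C_\beta(x)C_\beta(y).
\end{equation}
This power series has infinite radius of convergence, and there are finitely many bases. We may therefore sum and differentiate it term by term.

\emph{Step 2: Jensen's inequality.} From now on, let $z:=\rho^2$. Let $\mu_\beta$ be the spectral measure of $L$ at the vector $C_\beta$; its total mass is $\|C_\beta\|^2$. By \eqref{eq:mehler},
\[
\langle f_t,R_\rho\rangle=\sum_\beta\rho^{|\beta|}\langle C_\beta,e^{-tL}C_\beta\rangle=\sum_\beta z^{|\beta|}\int e^{-t(\lambda-|\beta|)}\,\mu_\beta(d\lambda).
\]
The positive measure $z^{|\beta|}\mu_\beta(d\lambda)$ on pairs $(\beta,\lambda)$ has total mass $Z:=\E[R_z(X,X)]$. So
\begin{equation}\label{eq:jensen}
\langle f_t,R_\rho\rangle\ge Ze^{-tJ/Z},\qquad\text{where}\quad J:=\sum_\beta z^{|\beta|}\bigl(\langle C_\beta,LC_\beta\rangle-|\beta|\,\|C_\beta\|^2\bigr).
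\end{equation}

\emph{Step 3: a single exchange.} Let $b_e:=(1-z)^2+z/p_e$. Since $p_e\le1$, we have $b_e\ge1-z\ge\frac12$. From \eqref{eq:R},
\[
R_z(x,x)=e^{kz}\prod_{a\in x}b_a\qquad\text{and}\qquad1-\frac{R_z(x,x-a+v)}{R_z(x,x)}=\frac{z}{p_ab_a}\,\mathbf1\{v\ne a\}.
\]
Thus \eqref{eq:mehler} and the formula for $L$ give
\[
\sum_\beta z^{|\beta|}\langle C_\beta,LC_\beta\rangle\le\E\Bigl[R_z(X,X)\sum_{a\in X}\frac z{p_ab_a}\Bigr].
\]
On the other hand, applying $z\frac d{dz}$ to $\E[R_z(X,X)]$ gives
\[
\sum_\beta|\beta|z^{|\beta|}\|C_\beta\|^2=\E\Bigl[R_z(X,X)\Bigl(kz+\sum_{a\in X}\frac z{p_ab_a}-\sum_{a\in X}\frac{2z(1-z)}{b_a}\Bigr)\Bigr].
\]
The terms $z/(p_ab_a)$ cancel on subtraction. As $b_a\ge1-z$, we are left with $J\le kzZ$.

\emph{Step 4: the total mass.} We use Jensen's inequality again, together with $\log b\ge(b-1)-(b-1)^2$ for $b\ge\frac12$. Since $b_e-1=z/p_e-(2z-z^2)$,
\[
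\log Z\ge kz+\sum_ep_e\log b_e\ge kz+(nz-2kz)-\Bigl(z^2\sum_ep_e^{-1}+4kz^2\Bigr)\ge\Lambda-3kz-\Lambda\delta.
\]
By \eqref{eq:jensen}, $\log\langle f_t,R_\rho\rangle\ge\Lambda-(t+3)k\rho^2-\Lambda\delta\ge\Lambda-3\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mom}]
Put $u_e:=(1+\hat\rho/p_e)^s-1\ge0$ and $w_e:=p_eu_e$. Let
\[
m:=\sum_ep_ew_e,\qquad V:=\sum_ep_ew_e^2,\qquad G(x):=\E\prod_{e\in x\cap Y}(1+u_e).
\]
Then $M_s=c(\rho)^sG$. We have $w_e\le2\hat\rho+\hat\rho^2/p_e$ and $\hat\rho=\rho+O(\rho^2)$. So \eqref{eq:small} shows that $w_e\le\frac12$ and $V=O(\eta)$ when $\eta$ is small.

Lemma~\ref{lem:lc}(i), applied to $Y$, gives $G(x)\le\exp(\sum_{e\in x}w_e)$. Apply it again, now to $X$, and use $e^y\le1+y+y^2$ on $[0,1]$:
\begin{equation}\label{eq:Gup}
\E[G(X)^j]\le\exp\Bigl(\sum_ep_e(e^{jw_e}-1)\Bigr)\le e^{jm+j^2V}\qquad\text{for }j\in\{1,2\}.
\end{equation}

For a matching lower bound, expand the product to get $\E[G(X)]=\sum_{A\subseteq E}\pi[A]^2u^A$. By Cauchy--Schwarz,
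\[
\Bigl(\sum_A\pi[A]w^A\Bigr)^2\le\E[G(X)]\prod_e(1+p_e^2u_e)\le\E[G(X)]\,e^m.
\]
By Jensen's inequality,
\[
\sum_A\pi[A]w^A=\E\prod_{e\in X}(1+w_e)\ge\exp\Bigl(\sum_ep_e\log(1+w_e)\Bigr)\ge e^{m-V/2}.
\]
Hence, $\E[G(X)]\ge e^{m-V}$.

In view of this and \eqref{eq:Gup}, it is enough to check that $s\log c(\rho)+m=F_s(\rho)+O(\eta)$. We have $m=F_s(\hat\rho)+sk\hat\rho$ and $\log c(\rho)=-k\hat\rho+O(k\rho^2)$. Moreover, \eqref{eq:F} gives
\[
|F_s(\hat\rho)-F_s(\rho)|\le n(\hat\rho^2-\rho^2)=O(\Lambda\rho).
\]
Both errors are $O(\eta)$, by \eqref{eq:small}.
\end{proof}

\section{Limit Profile for General Marginals}\label{sec:gen}

In this section we assume \eqref{eq:hyp} and take $t=\frac12\log n+\theta$, with $\theta$ fixed. Then
\[
\Lambda=e^{-2\theta}\qquad\text{and}\qquad\eta=O_\theta\Bigl(\frac{k\log n}n+\frac1{n\pmin}\Bigr)\to0.
\]

\begin{proof}[Outline of Proof]
Proposition~\ref{prop:main} lets us replace $f_t$ by $R_\rho$. For most $x$, Lemma~\ref{lem:mom} shows that $R_\rho(x,Y)$ has asymptotically the same fractional moments as a Poisson likelihood ratio. These moments determine the total-variation distance.
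\end{proof}

\begin{lem}\label{lem:match}
Let $(W_n)$ and $(W_n')$ be non-negative random variables with uniformly bounded second moments. Suppose that $\E[W_n^s]-\E[(W_n')^s]\to0$ for every rational $s\in(0,2)$. Then,
\[
\E(1-W_n)_+-\E(1-W_n')_+\to0.
\]
\end{lem}

\begin{proof}
By tightness, we may pass to a subsequence along which $W_n$ and $W_n'$ converge in law, say to $W$ and $W'$. By uniform integrability, these limits have equal moments of every rational order $s\in(0,2)$.

The function $s\mapsto\E[W^s;W>0]$ is analytic on $0<\operatorname{Re}s<2$, as is its analogue for $W'$. The two functions therefore agree on the line $\operatorname{Re}s=1$. There they are the Fourier transforms of the finite measures $\E[W;\log W\in\cdot\,]$ and $\E[W';\log W'\in\cdot\,]$. So the laws of $W$ and $W'$ agree on $(0,\infty)$, and hence on $[0,\infty)$. The claim follows, since $w\mapsto(1-w)_+$ is bounded and continuous on $[0,\infty)$.
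\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $D(x):=\E(1-R_\rho(x,Y))_+$. By Cauchy--Schwarz and Proposition~\ref{prop:main},
\begin{equation}\label{eq:replace}
\E|d_X(t)-D(X)|\le\|f_t-R_\rho\|=O\bigl((\eta e^\Lambda)^{1/2}\bigr)\to0.
\end{equation}
Let $\xi_e\sim\Pois(p_e^2)$ be independent, and let
\[
W_n:=\prod_e(1+\rho/p_e)^{\xi_e}e^{-p_e\rho}.
\]
This is the likelihood ratio of the two product measures in the theorem. Their distance is thus $\E(1-W_n)_+$. Also, $\E[W_n^s]=e^{F_s(\rho)}\le e^\Lambda$ for $s\in[0,2]$.

By Lemma~\ref{lem:mom},
\[
\E\bigl[(e^{-F_s(\rho)}M_s(X)-1)^2\bigr]=O(\eta)\to0.
\]
So $M_s(X)-\E[W_n^s]\to0$ in probability for each $s\in[0,2]$. Realise the initial states for different $n$ on one probability space. Every subsequence has a further subsequence along which this convergence holds almost surely, simultaneously for all rational $s\in(0,2]$. Along it, Lemma~\ref{lem:match} applies to $W_n$ and to $R_\rho(X,Y)$ conditionally on $X$. It gives $D(X)-\E(1-W_n)_+\to0$ almost surely. The same convergence therefore holds in probability along the full sequence. Combining this with \eqref{eq:replace} proves the theorem.
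\end{proof}

\section{Limit Profile for \texorpdfstring{$k\gtrsim\sqrt n$}{k at least of order sqrt(n)}}\label{sec:large}

We keep the notation of \S\ref{sec:gen} and now assume that the marginals are flat. By Theorem~\ref{thm:A} and Lemma~\ref{lem:match}, it is enough to identify the limit of $F_s(\rho)$.

\begin{proof}[Proof of Theorem~\ref{thm:B}(a) and (b)]
Let $h_s(w):=((1+w)^s-1-sw)/w^2$, with $h_s(0):=s(s-1)/2$. For $s\in[0,2]$, this function is continuous on $[0,\infty)$ and satisfies $|h_s|\le1$. We have
\[
F_s(\rho)=e^{-2\theta}\cdot\frac1n\sum_eh_s(\rho/p_e).
\]
By flatness and Markov's inequality, $\rho/p_e=(1+o(1))e^{-\theta}\sqrt n/k$ for all but $o(n)$ elements $e$.

In case (a), it follows that $F_s(\rho)\to e^{-2\theta}s(s-1)/2$. This is the logarithm of the $s$-th moment of the likelihood ratio of $\mathcal N(e^{-\theta},1)$ with respect to $\mathcal N(0,1)$.

In case (b), put $w:=e^{-\theta}/\sqrt\alpha$. Then $F_s(\rho)\to\alpha((1+w)^s-1-sw)$. This is the logarithm of the $s$-th moment of the likelihood ratio of $\Pois(\alpha+\alpha w)$ with respect to $\Pois(\alpha)$.

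In each case, Lemma~\ref{lem:match} gives the stated limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Here $k=N-1$, and $p_e$ is the effective resistance across $e$, by Kirchhoff's theorem. Let $\Delta$ be the maximal degree. Identify all vertices other than the endpoints of $e$. This can only increase the effective conductance across $e$, and it leaves a conductance of at most $1+(\Delta-1)/2$. Hence,
\[
p_e\ge2/(\Delta+1)\ge2/N.
\]
As $N\log N\ll n\le N^2$, both conditions in \eqref{eq:hyp} hold.

If the graph is $d$-regular, then $n=Nd/2$ and $k/n\le2/d$. So
\[
\sum_e\Bigl|p_e-\frac kn\Bigr|=2\sum_e\Bigl(\frac kn-p_e\Bigr)_+\le2n\Bigl(\frac2d-\frac2{d+1}\Bigr)=\frac{2N}{d+1}=o(k).
\]
The marginals are thus flat. Since $k^2/n\sim2N/d$, Theorem~\ref{thm:B} completes the proof.
\end{proof}

\section{Limit Profile for \texorpdfstring{$k\ll\sqrt n$}{k much smaller than sqrt(n)}}\label{sec:small}

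We now assume that $k^2\ll n\ll k^2\log k$ and $p_e\asymp k/n$. The parameter $\Lambda$ diverges in the cutoff window, but slowly enough for Proposition~\ref{prop:main} to remain effective.

\begin{proof}[Proof of Theorem~\ref{thm:B}(c)]
Note that $k\to\infty$. Let $t:=\log k+\theta$. Then
\[
\Lambda=e^{-2\theta}n/k^2=o(\log k),\qquad\delta=O(n/k^3),\qquad\eta=O\bigl((\log k)^2/k\bigr).
\]
So $\eta e^\Lambda\to0$, and \eqref{eq:replace} holds at this time too.

Two independent bases are typically disjoint, because $\E|X\cap Y|=\sum_ep_e^2=O(k^2/n)\to0$. When they are disjoint,
\[
R_\rho(X,Y)=c(\rho)=\exp\bigl(-k\rho+O(k\rho^2)\bigr)\to\exp(-e^{-\theta}).
\]
As $0\le(1-R_\rho)_+\le1$, it follows that $D(X)\to1-\exp(-e^{-\theta})$ in $L^1$. By \eqref{eq:replace}, so does $d_X(t)$.
\end{proof}

\section{Cutoff from the Worst Initial State}\label{sec:worst}

Let $\pi$ be a weighted matroid. Write $\pi_A$ for $\pi$ conditioned to contain $A$, and $\KL$ for relative entropy.

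\begin{proof}[Outline of Proof]
In \cite{ALOVV21}, an exchange inequality gives a warm start once every initial element has been replaced, and entropy decay is applied afterwards. We run these two stages simultaneously. We measure entropy relative to $\pi_A$, where $A$ is the set of initial elements not yet replaced. Each first replacement adds at most $\log k$, and each such contribution then decays at rate $1$.
\end{proof}

We use the following theorem of Cryan, Guo and Mousa \cite{CGM21}, stated in our time scale.

\begin{prop}[\cite{CGM21}]\label{prop:cgm}
For the bases-exchange walk of any log-concave measure $\pi'$, and any initial law $\mu_0$ on its bases, the law $\mu_t$ at time $t$ satisfies $\KL(\mu_t\|\pi')\le e^{-t}\KL(\mu_0\|\pi')$.
\end{prop}

\begin{lem}\label{lem:inject}
Let $a\in A$, and let $\mu$ be a law on the bases containing $A$. Let $\mu'$ be the law obtained by removing $a$ and inserting an element according to $q$. Then,
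\[
\KL(\mu'\|\pi_{A-a})\le\KL(\mu\|\pi_A)+\log k.
\]
\end{lem}

\begin{proof}
Fix a basis $S\supseteq A$, and let $B\supseteq A-a$ be another basis. If $a\in B$, set $v:=a$. Otherwise, the symmetric exchange property of matroids provides $v\in B\setminus S$ such that $S-a+v$ and $B-v+a$ are both bases. In either case, $B':=B-v+a$ contains $A$, and
\[
\pi(S)\pi(B)=\pi(S-a+v)\pi(B').
\]
The pair $(v,B')$ determines $B$. Summing over $B$ therefore gives
\begin{equation}\label{eq:exchange}
\pi(S)\,\pi[A-a]\le\pi[S-a]\,\pi[A].
\end{equation}

Let $j:=k-|A|+1\le k$. For $(k-1)$-sets $T\supseteq A-a$, define $\nu(T):=\pi[T]/(j\,\pi[A-a])$. This is a probability measure, and inserting an element according to $q$ turns it into $\pi_{A-a}$. By \eqref{eq:exchange}, $\pi_A(S)\le j\,\nu(S-a)$. The data-processing inequality now yields
\[
\KL(\mu'\|\pi_{A-a})\le\sum_S\mu(S)\log\frac{\mu(S)}{\nu(S-a)}\le\KL(\mu\|\pi_A)+\log j.\qedhere
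\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Place the elements of $x$ in $k$ slots with independent rate-$1$ clocks; an inserted element takes the slot just vacated. For $a\in x$, let $\tau_a$ be the first ring of the slot initially holding $a$. Let $A_t:=\{a\in x:\tau_a>t\}$. Let $\mu_t$ be the law of $X_t$ given $(\tau_a)_{a\in x}$, and set $K(t):=\KL(\mu_t\|\pi_{A_t})$. Then $K(0)=0$.

Between consecutive first rings, the set $A_t$ is fixed. The other elements perform the bases-exchange walk of the contraction by $A_t$, which is again a weighted matroid. So $K$ decays at rate at least $1$ on these intervals, by Proposition~\ref{prop:cgm}. At each $\tau_a$ it increases by at most $\log k$, by Lemma~\ref{lem:inject}. Hence,
\[
K(t)\le\log k\sum_{a\in x}e^{-(t-\tau_a)}\mathbf1\{\tau_a\le t\},\qquad\text{and so}\qquad\E[K(t)]\le kte^{-t}\log k.
\]
On the event $A_t=\emptyset$ we have $\pi_{A_t}=\pi$. By convexity and Pinsker's inequality,
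\[
d_x(t)\le\P(A_t\ne\emptyset)+\E\bigl[(K(t)/2)^{1/2}\bigr]\le ke^{-t}+\bigl(\tfrac12kte^{-t}\log k\bigr)^{1/2}.
\]
At $t=\log k+2\log\log k+\theta$, the right side tends to $(e^{-\theta}/2)^{1/2}$. This gives the bound on the mixing time.

For the lower bound, let $t:=(1-\varepsilon)\log k$. The overlap $|X_t\cap x|$ is at least $|A_t|$, which is binomial with mean $k^\varepsilon$. So the overlap is at least $k^\varepsilon/2$ with probability tending to $1$. In equilibrium, Markov's inequality gives
\[
\P\bigl(|Y\cap x|\ge k^\varepsilon/2\bigr)\le2k^{-\varepsilon}\sum_{e\in x}p_e\to0.
\]
Thus $d_x(t)\to1$. Finally, $\E\sum_{e\in X}p_e=\sum_ep_e^2$, so a suitable basis $x$ exists whenever $\sum_ep_e^2\le k^{o(1)}$.
\end{proof}

\end{document}
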